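\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Inf}{\operatorname{Inf}}

\begin{document}
\title{On Low-Degree Fourier Weight, Bourgain's Tail Theorem, and the Level-$k$ Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much Fourier weight a Boolean function of prescribed mean can carry on its first $k$ levels. We first show that, for functions with small influences, the problem is one-dimensional: for every $k$ and every mean, the optimum is approached by symmetric polynomial threshold functions of degree at most $k$. We then deduce Bourgain's tail theorem and junta theorem with their optimal constants. A balanced $\pm1$-valued function with influences at most $10^{-k}$ has weight at least $((2/\pi)^{3/2}-o(1))k^{-1/2}$ above level $k$, which is the tail of Majority. Thus Kalai's conjecture that Majority has the lightest tail, known to fail for $k=3$, is true asymptotically in $k$. Finally, with no assumption on influences, we find the exact dimension-free maximum of the level-$k$ weight at all sufficiently small densities. It is approached by a Hamming ball when $k$ is odd, and by two antipodal Hamming balls when $k$ is even.
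\end{abstract}

\section{Introduction}

The way the Fourier weight of a Boolean function is spread over the levels determines its noise sensitivity and how well it can be approximated by polynomials. This paper concerns the basic extremal question about that distribution: given the mean, how much weight can lie on the low levels?

Let $\X$ be uniform on $\{\pm1\}^n$. A function $f$ on the cube has an expansion $f(\mathbf x)=\sum_{T\subseteq[n]}\hat f_T\prod_{i\in T}x_i$. We write $f_j$ for its part of degree $j$, and put
\[
\W_j[f]:=\|f_j\|_2^2,\qquad \W_{\le k}:=\sum_{j\le k}\W_j,\qquad \W_{>k}:=\sum_{j>k}\W_j .
\]
The influence of coordinate $i$ is $\Inf_i[f]:=\sum_{T\ni i}\hat f_T^2$, and $\Inf_i^{\le k}[f]$ is the same sum restricted to $|T|\le k$. Boolean functions take values in $\{0,1\}$ unless stated otherwise, and sets are identified with their indicators. Let $\gamma$ be the standard Gaussian measure, $\phi$ and $\Phi$ its density and distribution function on $\R$, $\overline\Phi:=1-\Phi$, and $I(a):=\phi(\Phi^{-1}(a))$. For functions in $L^2(\gamma)$, the symbols $f_j$ and $\W_j$ refer to the Hermite expansion. The orthonormal Hermite polynomials on $\R$ are denoted by $h_j$.

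Two classical theorems limit the low-level weight. The first applies when no coordinate is influential.

\begin{thm}[Tail Bound \cite{Bourgain,KKO}]\label{thm:KKO}
There is a universal $c>0$ such that $\W_{>k}[f]\ge c\,a(1-a)k^{-1/2}$ for every Boolean $f$ of mean $a$ whose influences are small enough in terms of $k$ and $a$.
\end{thm}

Bourgain \cite{Bourgain} proved a bound of order $k^{-1/2-o(1)}$, and showed that functions with lighter tails are close to juntas. His theorem has been used in hardness of approximation and in metric embeddings; see \cite[Sec.~2]{MOO}. The correct order $k^{-1/2}$ is due to Kindler, Kirshner, and O'Donnell \cite{KKO}.

The natural candidate for the lightest tail is Majority. In the $\pm1$ normalization and in large dimension, its tail is $((2/\pi)^{3/2}+o(1))k^{-1/2}$. Kalai \cite{Kalai} conjectured that, among balanced transitive-symmetric functions, Majority maximizes $\W_{\le k}$ for every $k$. Mossel, O'Donnell, and Oleszkiewicz \cite{MOO} proved that Majority maximizes the noise stability $\sum_j\rho^j\W_j$ in the low-influence limit, using Borell's theorem \cite{Borell}. They also disproved Kalai's conjecture for $k=3$. So the sharp cutoff at level $k$ does not obey Borell's theorem, and the following question remains.

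\begin{problem}\label{prob:tail}
Which low-influence functions of mean $a$ maximize $\W_{\le k}$? As $k\to\infty$, can their tails be lighter than that of a Hamming ball by a constant factor?
\end{problem}

The second classical theorem applies to small sets.

\begin{thm}[Level-$k$ Inequality {\cite{KKL}, \cite[Sec.~9.5]{OD}}]
If $f$ is Boolean of mean $a$ and $1\le k\le2\ln\frac1a$, then $\W_{\le k}[f]\le a^2\left(\frac{2e}{k}\ln\frac1a\right)^k$.
\end{thm}

The case $k=1$ is a form of Chang's lemma. For this case, Yu \cite{Yu} showed that the exact dimension-free maximum of $\W_1$ is $I(a)^2$ for all sufficiently small $a$, and Fang and Huang \cite{FH} settled $a=1/8$. Both proofs use the fact that the level-$1$ part is a sum of independent variables. For higher levels, moments of Hermite and Krawtchouk polynomials and their extremal properties were studied by Larsson-Cohn \cite{LC} and by Kirshner and Samorodnitsky \cite{KS}. Recent inequalities between different levels appear in \cite{CLWW}. These works do not give the exact maximum at a fixed density.

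\begin{problem}\label{prob:small}
For $k\ge2$ and small $a$, what is the supremum of $\W_k[f]$ over all dimensions and all Boolean $f$ of mean $a$?
\end{problem}

\subsection{Our Contributions}
\begin{enumerate}
\item We reduce the first part of Problem~\ref{prob:tail} to the real line. For every $k$ and $a$, the maximum of $\W_{\le k}$ in Gaussian space is attained by a set $\{p(x_1)>0\}$ with $\deg p\le k$. This maximum is also the low-influence optimum on the cube (Theorem~\ref{thm:reduction}).
\item We answer the second part in the negative, which gives the optimal constant in Theorem~\ref{thm:KKO}. If $f$ is Boolean of mean $a$ and its influences are at most $10^{-k}$, then
\[
\W_{>k}[f]\ge\frac{I(a)-o(1)}{\pi\sqrt k}\qquad(k\to\infty),
\]
and Hamming balls show that this is best possible. We prove a version for arbitrary Boolean functions (Theorem~\ref{thm:tail}), which yields Bourgain's junta theorem with the optimal distance to a junta (Corollary~\ref{cor:junta}).
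\item We resolve Problem~\ref{prob:small} for every $k$ (Theorem~\ref{thm:small}). For $0<a\le a_k$, the supremum is
\begin{equation}\label{eq:levelk}
\begin{cases}
\frac1k\,\phi(t)^2h_{k-1}(t)^2\ \text{ with }\overline\Phi(t)=a,& k\text{ odd},\\[1mm]
\frac4k\,\phi(t)^2h_{k-1}(t)^2\ \text{ with }2\overline\Phi(t)=a,& k\text{ even},
\end{cases}
\end{equation}
and it is not attained in any finite dimension. For odd $k$, Hamming balls also give the supremum of $\W_{\le k}$ in this range.
\end{enumerate}
The $o(1)$ in the second item is obtained by compactness, and we do not estimate the thresholds $a_k$.

\subsection{Preliminaries}

Throughout, $Z$ is a standard Gaussian variable and $\Z$ a standard Gaussian vector. We identify a function on the cube with its multilinear polynomial. If $F$ is multilinear of degree at most $k$, hypercontractivity gives $\|F\|_q\le(q-1)^{k/2}\|F\|_2$ for $q\ge2$. We use the invariance principle \cite{MOO}, \cite[Sec.~11.6]{OD} in the following form: replacing the $X_i$ with $i\notin J$ by independent Gaussians changes $\E\psi(F)$ by at most
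\begin{equation}\label{eq:inv}
9^k\,\|\psi''''\|_\infty\sum_{i\notin J}\Inf_i[F]^2 .
\end{equation}
We apply it to translates of $\Psi_s(u):=s\ln(1+e^{u/s})$, $s>0$. This function satisfies
\[
u_+\le\Psi_s(u)\le u_++s,\qquad 0<\Psi_s'<1,\qquad \Psi_s''>0,\qquad |\Psi_s''''|\le s^{-3}.
\]
For any $f$ with values in $[0,1]$ and mean $a$, any $P$, and any $\tau\in\R$,
\begin{equation}\label{eq:dual}
\E[fP]\le a\tau+\E(P-\tau)_+,
\end{equation}
with equality if $f=1\{P>\tau\}$. We also recall that $\int_t^\infty h_j\,d\gamma=\phi(t)h_{j-1}(t)/\sqrt j$.

For a unit vector $\bc\in\R^n$, put
\[
S:=\bc\cdot\X,\qquad \eta:=\Big(\sum_ic_i^4\Big)^{1/2},\qquad L_j(\bz):=\frac{(\bc\cdot\bz)^j}{\sqrt{j!}} .
\]
Note that $\|\bc\|_\infty^2\le\eta\le\|\bc\|_\infty$. Let $\tilde L_j$ be the multilinear part of $L_j$, obtained by deleting all monomials with a repeated variable.

\begin{lem}\label{lem:newton}
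With constants $C_j$ depending only on $j$,
\begin{gather*}
|\tilde L_j(\X)-h_j(S)|\le C_j\eta(1+|S|)^{j-2},\\
|(L_j-\tilde L_j)(\bc)|\le C_j\eta^2,\qquad |\nabla(L_j-\tilde L_j)(\bc)|\le C_j\eta\|\bc\|_\infty .
\end{gather*}
\end{lem}
\begin{IEEEproof}
Let $\pi_r(\bz):=\sum_i(c_iz_i)^r$. As formal power series,
\[
\sum_j\frac{u^j\tilde L_j(\bz)}{\sqrt{j!}}=\prod_i(1+uc_iz_i)=\exp\Big(\sum_{r\ge1}\frac{(-1)^{r-1}u^r\pi_r(\bz)}{r}\Big).
\]
On the cube, $\pi_1=S$, $\pi_2=1$, and $|\pi_r|\le\sum_i|c_i|^3\le\eta$ for $r\ge3$. Comparing with $e^{uS-u^2/2}=\sum_ju^jh_j(S)/\sqrt{j!}$ gives the first bound. At $\bz=\bc$ we have $\pi_1=|\nabla\pi_1|=1$, while $|\pi_r|\le\eta^2$ and $|\nabla\pi_r|\le r\eta\|\bc\|_\infty$ for $r\ge2$. Comparing with $e^{u\pi_1}$ gives the other two.
\end{IEEEproof}

All our extremal examples come from the following construction. Let $B\subseteq\R$ be a finite union of intervals, and let $f^{(n)}:=1_B(n^{-1/2}\sum_iX_i)$. By symmetry, $\Inf_i^{\le k}[f^{(n)}]\le k/n$, and the level-$j$ part of $f^{(n)}$ is a multiple of $\tilde L_j$ with $c_i=n^{-1/2}$. Lemma~\ref{lem:newton} and the central limit theorem give
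\begin{equation}\label{eq:clt}
\W_j[f^{(n)}]\to\W_j[B],\qquad \W_{>k}[f^{(n)}]\to\W_{>k}[B]\qquad(n\to\infty).
\end{equation}
If $\gamma(B)$ is dyadic, changing an $o(1)$ fraction of the values makes the mean exactly $\gamma(B)$.

\subsection{Organization}

Section~\ref{sec:reduction} contains the reduction to one dimension. In Section~\ref{sec:tail} we analyze the resulting problem for large $k$ and obtain the sharp tail bound. Section~\ref{sec:small}, which is independent of those two sections, treats small densities. Section~\ref{sec:open} lists open problems.

\section{Reduction to One Dimension}\label{sec:reduction}

For $w=(w_1,\dots,w_k)$ with nonnegative entries, put
\[
\W_w:=\sum_{j=1}^kw_j\W_j,\qquad M_w(a):=\sup\{\W_w[B]:B\subseteq\R,\ \gamma(B)=a\},
\]
and let $\|P\|_w^2:=\sum_{j:\,w_j>0}\|P_j\|_2^2/w_j$. Maximizing $\W_{\le k}$ at a given mean corresponds to $w=(1,\dots,1)$.

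\begin{thm}[Dimension Reduction]\label{thm:reduction}
Let $1\ge w_1\ge\dots\ge w_k>0$ and $0<a<1$.
\begin{enumerate}
\item Every $f:\R^n\to[0,1]$ of Gaussian mean $a$ satisfies $\W_w[f]\le M_w(a)$. The supremum $M_w(a)$ is attained by a set $\{p>0\}$ with $\deg p\le k$.
\item Every $f:\{\pm1\}^n\to[0,1]$ of mean $a$ with $\max_i\Inf_i^{\le k}[f]\le\iota$ satisfies
\[
\W_w[f]\le M_w(a)+4(9^kk\iota)^{1/4}.
\]
\end{enumerate}
\end{thm}

By \eqref{eq:clt}, the value $M_w(a)$ in the second part is approached by symmetric polynomial threshold functions.

The proof tests a second variation against translations. This idea was used for Gaussian perimeter by Barchiesi, Brancolini, and Julin \cite{BBJ}, and for noise stability by Heilman and Tarter \cite{HT}. We apply it to a smooth, finite-dimensional dual problem. It then needs only the monotonicity of $w$, and no positivity of a kernel.

\begin{IEEEproof}
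By continuity in $w$, it suffices to prove the two inequalities when $w_1>\dots>w_k$. Let $\mathcal P$ be the space of polynomials on $\R^n$ of degree at most $k$ and Gaussian mean zero. For $s>0$ and $P\in\mathcal P$, define
\[
\mathcal J(P):=\min_{\tau\in\R}\big\{a\tau+\E\Psi_s(P(\Z)-\tau)\big\}-\tfrac12\|P\|_w^2 .
\]

\medskip\noindent\emph{Step 1: A maximizer of $\mathcal J$ depends on one linear form.}
The minimizing $\tau$ is the unique solution of $\E\Psi_s'(P-\tau)=a$. By the implicit function theorem, $\mathcal J$ is smooth. Since $\mathcal J(P)\le\|P\|_2+s-\frac12\|P\|_w^2$, it has a maximizer $P$. Put $g:=\Psi_s'(P-\tau)$ and $\omega:=\Psi_s''(P-\tau)$. The first- and second-order conditions are
\begin{equation}\label{eq:EL}
P_j=w_jg_j\quad(1\le j\le k),\qquad
\E[\omega Q^2]-\frac{(\E[\omega Q])^2}{\E\omega}\le\|Q\|_w^2\quad(Q\in\mathcal P).
\end{equation}
Let $v$ be orthogonal to the vector $\E\nabla P$, and take $Q:=\partial_vP\in\mathcal P$. Then $\omega Q=\partial_vg$. Differentiation lowers the Hermite level by one, so
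\[
(\omega Q)_j=\partial_v(g_{j+1})=Q_j/w_{j+1},\qquad 0\le j\le k-1 .
\]
Hence $\E[\omega Q]=0$ and $\E[\omega Q^2]=\sum_{j=1}^{k-1}\|Q_j\|_2^2/w_{j+1}$. The inequality in \eqref{eq:EL} becomes
\[
\sum_{j=1}^{k-1}\Big(\frac1{w_{j+1}}-\frac1{w_j}\Big)\|Q_j\|_2^2\le0,
\]
which forces $Q=0$. Therefore $P(\bz)=p(u\cdot\bz)$ for a unit vector $u$ and a univariate polynomial $p$.

\medskip\noindent\emph{Step 2: The upper bounds.}
If $p\neq0$, choose $\tau$ so that $B:=\{p>\tau\}$ has measure $a$. Then
\begin{equation}\label{eq:Jmax}
\max\mathcal J\le\int_Bp\,d\gamma+s-\tfrac12\|p\|_w^2\le\tfrac12\W_w[B]+s\le\tfrac12M_w(a)+s .
\end{equation}
The final bound is trivial if $p=0$.

Given $f$, take $P:=\sum_{j=1}^kw_jf_j$, so that $\E[fP]=\|P\|_w^2=\W_w[f]$. In the Gaussian case, \eqref{eq:dual} gives $\frac12\W_w[f]\le\mathcal J(P)$, and we let $s\to0$ in \eqref{eq:Jmax}. On the cube, $P$ is multilinear, so $\|P\|_w$ is the same for $\X$ and $\Z$. Moreover $\sum_i\Inf_i[P]^2\le k\iota$. By \eqref{eq:dual} and \eqref{eq:inv},
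\[
\tfrac12\W_w[f]\le\mathcal J(P)+9^kk\iota\,s^{-3}.
\]
Choosing $s=(9^kk\iota)^{1/4}$ proves the second part.

\medskip\noindent\emph{Step 3: Attainment.}
The functions $\R\to[0,1]$ of mean $a$ form a weakly compact subset of $L^2(\gamma)$, on which $\W_w$ is weakly continuous. Let $f$ be a maximizer. The polynomial $p:=\sum_jw_jf_j$ is nonconstant, because a half-line has $\W_1>0$. By convexity of $\W_w$, the function $f$ also maximizes $\int fp\,d\gamma$. So $f=1\{p>\tau\}$ almost everywhere for some $\tau$.
\end{IEEEproof}

\section{Sharp Form of Bourgain's Theorem}\label{sec:tail}

\begin{thm}[Sharp Tail Bound]\label{thm:tail}
There is a universal sequence $\varepsilon_k\to0$ with the following property. Let $f:\{\pm1\}^n\to\{0,1\}$ and $J:=\{i:\Inf_i^{\le k}[f]>k10^{-k}\}$. Then $|J|\le10^k$ and
\begin{equation}\label{eq:tail}
\pi\sqrt k\,\W_{>k}[f]\ \ge\ \E\,I\big(\E[f\mid\X_J]\big)-\varepsilon_k .
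\end{equation}
In particular, if $J=\emptyset$ and $\E f=a$, then $\pi\sqrt k\,\W_{>k}[f]\ge I(a)-\varepsilon_k$. For Hamming balls of density tending to $a\in(0,1)$,
\[
\lim_{k\to\infty}\lim_{n\to\infty}\pi\sqrt k\,\W_{>k}=I(a).
\]
\end{thm}

A transitive-symmetric function has $\Inf_i^{\le k}\le k/n$. So $J=\emptyset$ once $n\ge10^k$, and Kalai's conjecture holds up to a factor $1-o(1)$ in the tail.

\begin{cor}[Sharp Junta Theorem]\label{cor:junta}
Let $F:\{\pm1\}^n\to\{\pm1\}$ satisfy $\W_{>k}[F]\le\theta\,(2/\pi)^{3/2}k^{-1/2}$. Then $F$ differs from a $\pm1$-valued function of at most $10^k$ coordinates on at most a fraction $\theta/2+2\varepsilon_k$ of the cube. For each $\theta\in(0,1]$, the constant $\theta/2$ is optimal, even if $10^k$ is replaced by any other function of $k$.
\end{cor}

By Theorem~\ref{thm:reduction}, the essential case is that of subsets of $\R$. There we show that every jump of the limiting set contributes a fixed amount to the tail, however the sets oscillate near the jump. This local statement follows from an exact inequality on the circle.

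\subsection{An inequality on the circle}

We use Rogosinski's theorem \cite{Rog}, \cite[Ch.~6]{Duren}: if $u=\sum u_jz^j$ and $v=\sum v_jz^j$ are analytic in the unit disk $\mathbb D$, $v$ is injective, $u(0)=v(0)$, and $u(\mathbb D)\subseteq v(\mathbb D)$, then $\sum_{j=1}^N|u_j|^2\le\sum_{j=1}^N|v_j|^2$ for every $N$.

\begin{lem}\label{lem:circle}
Let $F:\R/\mathbb Z\to[0,1]$ have mean $\theta\in[\frac14,\frac34]$. Then, with a universal implied constant,
\[
\int F(1-F)+\sum_{|j|>N}|\hat F(j)|^2\ge\frac1{\pi^2N}-O(N^{-2}).
\]
\end{lem}
\begin{IEEEproof}
The real part of $u(z):=\theta+2\sum_{j\ge1}\hat F(j)z^j$ is the Poisson integral of $F$. So $u$ maps $\mathbb D$ into the strip $0<\operatorname{Re}u<1$. When $F$ is the indicator of an arc of length $\theta$, this map is a conformal bijection onto the strip. By Rogosinski's theorem, the arc maximizes $\sum_{|j|\le N}|\hat F(j)|^2$. The left side of the lemma equals $\theta-\sum_{|j|\le N}|\hat F(j)|^2$, so it is at least
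\[
2\sum_{j>N}\frac{\sin^2(\pi j\theta)}{\pi^2j^2}=\sum_{j>N}\frac{1-\cos(2\pi j\theta)}{\pi^2j^2}.
\]
Summation by parts bounds the contribution of the cosines by $O(N^{-2})$.
\end{IEEEproof}

\subsection{Hermite tails on the line}

\begin{prop}\label{prop:line}
Let $k\to\infty$ along any sequence, and let $B_k\subseteq\R$ satisfy $\gamma(B_k)\to a$. Then
\[
\liminf\pi\sqrt k\,\W_{>k}[B_k]\ge I(a).
\]
\end{prop}
\begin{IEEEproof}
Write $f:=1_{B_k}$, $g:=\sum_{j\le k}f_j$, and $\lambda:=\sqrt k$, suppressing the dependence on $k$. Let $\nu_k$ be the measure $\lambda(f-g)^2dx$, so that $\lambda\W_{>k}[B_k]=\int\phi\,d\nu_k$. We may assume that the lower limit is finite and is a limit. Passing to a subsequence, we may also assume that $\nu_k$ converges vaguely to a locally finite measure $\nu$. It suffices to prove that $\int\phi\,d\nu\ge I(a)/\pi$.

\medskip\noindent\emph{Step 1: Locally, $g$ has frequencies at most $(1+o(1))\lambda$.}
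Write $\hat u(\xi):=\int u(x)e^{-i\xi x}dx$. We claim that for $\chi\in C_c^\infty(\R)$, $\epsilon>0$, and large $k$,
\begin{equation}\label{eq:band}
|\widehat{\chi g}(\xi)|\le C_{\chi,\epsilon}|\xi|^{-4}\qquad\text{whenever }|\xi|\ge(1+\epsilon)\lambda .
\end{equation}
The functions $\psi_j:=h_j\sqrt\phi$ are orthonormal in $L^2(dx)$ and satisfy $2\psi_j'=\sqrt j\,\psi_{j-1}-\sqrt{j+1}\,\psi_{j+1}$. The function $u:=g\sqrt\phi$ lies in the span of $\psi_0,\dots,\psi_k$ and has norm at most $1$. Hence $\|u^{(m)}\|_2\le(k+m)^{m/2}$ for every $m$. Put $b:=(1+\epsilon)^{1/3}$ and $m:=\lfloor(b^2-1)k\rfloor$. For $|\xi|\ge b^3\lambda$ and large $k$, Plancherel's theorem gives
\[
\Big(\frac1{2\pi}\int_{|y|>|\xi|/b}|\hat u(y)|^2dy\Big)^{1/2}\le\Big(\frac{b^2\lambda}{|\xi|}\Big)^m\le\Big(\frac{b^2\lambda}{|\xi|}\Big)^4b^{4-m}\le|\xi|^{-4}.
\]
Now $2\pi\widehat{\chi g}$ is the convolution of $\hat u$ with the Fourier transform of $\chi/\sqrt\phi$, which is a fixed Schwartz function. Splitting the convolution at $|y|=|\xi|/b$ and applying Cauchy--Schwarz to each part proves \eqref{eq:band}.

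\medskip\noindent\emph{Step 2: The limiting set.}
Let $K$ be a Schwartz function with $\hat K=1$ on $[-2,2]$, and let $K_\lambda(x):=\lambda K(\lambda x)$. By \eqref{eq:band}, $(\chi g)'=K_\lambda'*(\chi g)+O(1)$ uniformly. Also,
\[
\|K_\lambda'*(\chi g)\|_\infty\le\|K'_\lambda\|_1\|\chi f\|_\infty+\|K_\lambda'\|_2\|\chi(g-f)\|_2=O(\lambda)+O(\lambda^{3/2}\lambda^{-1/2}).
\]
Thus $|g'|=O(\lambda)$ on each compact interval. If $g=\frac12$ at a point of such an interval, then $|f-g|\ge\frac14$ on a surrounding interval of length of order $1/\lambda$.

Let $\mathcal Z$ be the set of points $z$ such that every neighborhood of $z$ meets $\{g=\frac12\}$ for infinitely many $k$. We have just shown that the points of $\mathcal Z$ are atoms of $\nu$, with masses bounded below on compact sets. So $\mathcal Z$ is locally finite.

Pass to a further subsequence so that, for each component of $\R\setminus\mathcal Z$, the function $g-\frac12$ eventually has one fixed sign on every compact subset of that component. Let $B$ be the union of the components with positive sign. On each compact subset of $\R\setminus\mathcal Z$, for large $k$,
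\begin{equation}\label{eq:quiet}
|f-1_B|\le4(f-g)^2 .
\end{equation}
Consequently $f\to1_B$ locally in $L^1$, and $\gamma(B)=a$.

\medskip\noindent\emph{Step 3: Each jump $z$ of $1_B$ satisfies $\nu(\{z\})\ge1/\pi$.}
Choose $\ell>0$ so that $z$ is the only point of $\mathcal Z$ in $D:=[z-\ell,z+\ell]$. Let $D':=\{x:\ell/2\le|x-z|\le\ell\}$. Take a smooth $\chi$ with $0\le\chi\le1$, supported in the interior of $D$ and equal to $1$ on $D\setminus D'$. On $D$, define
\[
F:=\chi f+(1-\chi)1_B,\qquad G:=\chi g+(1-\chi)1_B .
\]
Extend both to functions of period $4\ell$ by reflection in the endpoints of $D$. The mean of $F$ tends to $\frac12$. The extension of $(1-\chi)1_B$ is smooth and independent of $k$.

The $j$th Fourier coefficient corresponds to the frequency $\pi j/(2\ell)$. So with $N:=\lceil2\ell(1+\epsilon)\lambda/\pi\rceil$, the bound \eqref{eq:band} gives $\sum_{|j|>N}|\hat G(j)|^2=O(\lambda^{-7})$. Since $F-G=\chi(f-g)$ on $D$, Lemma~\ref{lem:circle} and the triangle inequality yield
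\[
\frac1{\pi^2N}\le\frac1{2\ell}\int_D\big[F(1-F)+(f-g)^2\big]dx+o(1/\lambda).
\]
On $D$, the function $F(1-F)$ is at most $\frac14$, and it vanishes unless $x\in D'$ and $f(x)\ne1_B(x)$. By \eqref{eq:quiet}, it is at most $(f-g)^21_{D'}$. Multiplying by $2\ell\lambda$ and letting $k\to\infty$, we get
\[
\frac1{\pi(1+\epsilon)}\le\nu(D)+\nu(D').
\]
As $\ell\to0$, we have $\nu(D)\to\nu(\{z\})$ and $\nu(D')\to0$. Letting $\epsilon\to0$ completes Step~3.

Finally, the sum of $\phi(z)$ over the jumps of $1_B$ is the Gaussian perimeter of $B$. By the Gaussian isoperimetric inequality, it is at least $I(a)$. Hence $\int\phi\,d\nu\ge I(a)/\pi$.
\end{IEEEproof}

For a set $A$ of measure $a$ we have $\W_{>k}[A]=a-a^2-\sum_{j=1}^k\W_j[A]$. So Theorem~\ref{thm:reduction}, Proposition~\ref{prop:line}, and the compactness of $[0,1]$ give a sequence $\varepsilon_k'\to0$ such that
\begin{equation}\label{eq:gausstail}
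\pi\sqrt k\,\W_{>k}[A]\ge I(\gamma(A))-\varepsilon'_k\qquad\text{for all $n$ and all measurable }A\subseteq\R^n .
\end{equation}

\subsection{Application to the hypercube}

As in \cite{KKO}, we pass from Gaussian space to the cube by the invariance principle.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:tail}]
Put $g:=\sum_{j\le k}f_j$ and $W:=\W_{>k}[f]=\E(f-g)^2$. We may assume $W\le k^{-1/2}$, since otherwise \eqref{eq:tail} is trivial. From $\sum_i\Inf_i[g]\le k$ we get
\[
|J|\le10^k,\qquad \sum_{i\notin J}\Inf_i[g]^2\le k^210^{-k}.
\]
The squared distance from $u$ to $\{0,1\}$ is $u^2-2(u-\frac12)_+$. Replacing the coordinates outside $J$ by Gaussians preserves $\E g^2$. By \eqref{eq:inv} with $\Psi_{1/k}$, it changes $\E(g-\frac12)_+$ by at most $1/k+k^5(9/10)^k=O(1/k)$. Hence the sets $A_y:=\{\bz:g(y,\bz)>\frac12\}$, $y\in\{\pm1\}^J$, satisfy
\[
\E_y\|1_{A_y}-g(y,\cdot)\|_{L^2(\gamma)}^2\le W+O(1/k).
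\]
Since $g(y,\cdot)$ has degree at most $k$, it follows that $\E_y\W_{>k}[A_y]\le W+O(1/k)$. Since its Gaussian mean is $\E[g\mid\X_J=y]$, it also follows that
\[
\E_y\big|\gamma(A_y)-\E[f\mid\X_J=y]\big|=O(k^{-1/4}).
\]
Averaging \eqref{eq:gausstail} over $y$ and using the uniform continuity of $I$ proves \eqref{eq:tail}.

For Hamming balls, by \eqref{eq:clt} it suffices to consider $B=(t,\infty)$. The standard formula for Gaussian quadrant probabilities gives, as $\rho\uparrow1$,
\[
\sum_{k\ge0}\rho^k\W_{>k}[B]=\frac{\gamma(B)-\sum_j\rho^j\W_j[B]}{1-\rho}
=\frac1{1-\rho}\int_\rho^1\frac{e^{-t^2/(1+r)}}{2\pi\sqrt{1-r^2}}\,dr\sim\frac{\phi(t)}{\sqrt{\pi(1-\rho)}} .
\]
The sequence $\W_{>k}[B]$ is monotone. Karamata's Tauberian theorem \cite[Sec.~XIII.5]{Feller} therefore gives $\W_{>k}[B]\sim\phi(t)/(\pi\sqrt k)$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:junta}]
For $f:=(1+F)/2$, the hypothesis reads $\pi\sqrt k\,\W_{>k}[f]\le\theta/\sqrt{2\pi}$. By concavity, $I(u)\ge\sqrt{2/\pi}\min\{u,1-u\}$. So by \eqref{eq:tail}, rounding $\E[f\mid\X_J]$ to $\{0,1\}$ makes an error with probability at most $\theta/2+\sqrt{\pi/2}\,\varepsilon_k$.

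For optimality, take a dyadic $\theta'<\theta$ and a set $D\subseteq\{\pm1\}^r$ of density $\theta'$. Let $F(y,\mathbf x)$ be the majority of $\mathbf x\in\{\pm1\}^n$ if $y\in D$, and $1$ otherwise. As $n\to\infty$ and then $k\to\infty$, its tail is $(\theta'+o(1))(2/\pi)^{3/2}k^{-1/2}$. As $n\to\infty$, its distance from the functions of any bounded number of coordinates tends to $\theta'/2$.
\end{IEEEproof}

\section{Small-Density Gaussian Optimality at Every Level}\label{sec:small}

We now drop the assumption on influences. Fix $k\ge2$, and let $w_k=1$ and $w_1,\dots,w_{k-1}\in[0,1]$. No monotonicity is assumed. Define a family $\mathcal B_w(a)$ of subsets of $\R$ of measure $a$ as follows.
\begin{itemize}
\item If $k$ is odd, it consists of the half-line $(t,\infty)$.
\item If $k$ is even and $w_j=0$ for all odd $j$, it consists of the symmetric set $\{|x|>t\}$.
\item Otherwise, it consists of the sets $(-\infty,-t_-)\cup(t_+,\infty)$, with $t_\pm=\infty$ allowed.
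\end{itemize}

\begin{thm}[Small-Density Optimality]\label{thm:small}
There is $a_k>0$, depending only on $k$, such that every $f:\{\pm1\}^n\to[0,1]$ of mean $a\in(0,a_k]$ satisfies
\[
\W_w[f]<\max_{B\in\mathcal B_w(a)}\W_w[B].
\]
For dyadic $a$, the right side is the supremum over all $n$ and all Boolean $f$ of mean $a$.
\end{thm}

The choice $w=(0,\dots,0,1)$ gives \eqref{eq:levelk}, and $w=(1,\dots,1)$ gives the result for $\W_{\le k}$. The theorem also extends the stop-loss inequality of \cite{Yu} from Rademacher sums to Rademacher chaos.

\begin{cor}\label{cor:chaos}
If $P$ is multilinear and homogeneous of degree $k$ with $\|P\|_2=1$, and $\tau\ge a_k^{-1/2}$, then
\[
\E(P(\X)-\tau)_+<\E(h_k(Z)-\tau)_+ .
\]
\end{cor}

In the rest of this section, $C$ and the constants implied by $\lesssim$, $\asymp$, and $O(\cdot)$ depend only on $k$. Let $P$ be multilinear of degree at most $k$, with mean zero and $\|P\|_2\le1$. Choose a unit vector $\bc$ maximizing $P_k$ on the unit sphere. After changing the signs of some coordinates, we may assume $c_i\ge0$. With $S$, $\eta$, and $L_j$ as in the preliminaries, define
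\begin{equation}\label{eq:defs}
\beta_j:=\sqrt{j!}\,P_j(\bc),\quad p:=\sum_{j=1}^k\beta_jh_j,\quad \delta^2:=\|P\|_2^2-\sum_{j=1}^k\beta_j^2,\quad R:=P(\X)-p(S).
\end{equation}
Here $\delta$ measures the distance of $P$ from the polynomials in one linear form. The main step compares $P(\X)$ with $p(Z)$.

\begin{prop}[Stop-Loss Comparison]\label{prop:stoploss}
There are $\delta_0,\tau_0>0$, depending only on $k$, such that if $\beta_k\ge\frac12$, $\delta\le\delta_0$, and $\tau\ge\tau_0$, then
\[
\E(P(\X)-\tau)_+\le\E(p(Z)-\tau)_++C\delta^2\tau^{1-1/k}\,\gamma(p>\tau).
\]
\end{prop}

Renormalizing $p$ will gain an amount of order $\delta^2\tau\,\gamma(p>\tau)$, which exceeds this error term.

\subsection{Exponential tilting and the remainder}

We follow \cite{Yu} in using an exponential tilt along $S$. For $t\ge1$, put
\[
\Delta:=\frac{t^2}2-\sum_i\ln\cosh(tc_i),\qquad \E_t[H]:=\frac{\E[He^{tS}]}{\E e^{tS}} .
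\]
Under the tilted law the $X_i$ are independent with means $m_i:=\tanh(tc_i)$, and
\begin{equation}\label{eq:tilt}
\E H=e^{-t^2/2-\Delta}\,\E_t[He^{-t(S-t)}].
\end{equation}
We write $\|\cdot\|_{q,t}$ for the tilted $L^q$ norm. The next lemma collects what we need from \cite{Yu}. Its first part is Lemma~2 there, and its second part is the bound obtained in the two cases of the proof of Theorem~4 there.

\begin{lem}[\cite{Yu}]\label{lem:yu}
We have
\[
\sum_ic_i^2m_i^2\le\frac{48\Delta}{t^2},\qquad t-\bc\cdot\bmm\le\frac{48\Delta}t,\qquad
t^4\eta^2\le1152\Delta(1+\Delta),\qquad t^2\|\bc\|_\infty^2\le1+48\Delta .
\]
For all $t$ larger than a universal constant,
\[
\E(S-t)_+\le\max\{\tfrac12,\,e^{-\Delta}(1+\Delta/2)\}\,\E(Z-t)_+ .
\]
\end{lem}

The maximum in the last bound is at most $1-\frac13\min\{\Delta,1\}$.

\begin{lem}[Remainder estimates]\label{lem:R}
Let $\beta_k\ge\frac12$ and $t\ge1$. Then $0<\eta\lesssim\delta$, and
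\begin{align}
\|R\|_q&\lesssim\delta q^{k/2}, && q\ge2,\label{eq:R0}\\
\|R\|_{q,t}&\lesssim\delta t^{k-2}(q+\Delta), && 1\le q\le20t^2,\label{eq:R1}\\
|\E_t[Re^{i\xi S}]|&\lesssim|\E_te^{i\xi S}|\,(1+|\xi|)^{k+4}(1+\Delta)^2t^k\delta\eta, && |\xi|\le1/\|\bc\|_\infty .\label{eq:R2}
\end{align}
\end{lem}
\begin{IEEEproof}
For polynomials $F$ of degree at most $k$, put $\|F\|_*^2:=\sum_j|\nabla^jF(0)|^2/j!$, where $|\cdot|$ is the Hilbert--Schmidt norm. Distinct monomials are orthogonal for this norm, and it equals $\|F\|_2$ when $F$ is multilinear. By Taylor's formula,
\begin{equation}\label{eq:deriv}
|\nabla^jF(\bz)|\lesssim\|F\|_*(1+|\bz|)^{k-j},\qquad \bz\in\mathbb C^n .
\end{equation}
In this part of the proof, subscripts denote homogeneous components. We have $\|L_j\|_*=1$ and $\langle P_j,L_j\rangle_*=\beta_j$. Thus $|\beta_j|\le\|P_j\|_2$, and
\[
V:=P-\sum_j\beta_jL_j\qquad\text{satisfies}\qquad \|V\|_*=\delta,\quad V_j(\bc)=0\ \text{ for all } j .
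\]
By the choice of $\bc$, the vector $\nabla V_k(\bc)$ is parallel to $\bc$. Euler's identity then gives $\nabla V_k(\bc)=0$. Since $P$ is multilinear, the diagonal entries of $\nabla^2V_k(\bc)$ are $-\beta_kk(k-1)c_i^2/\sqrt{k!}$. So \eqref{eq:deriv} gives $\eta\lesssim\delta$.

\medskip\noindent\emph{Step 1: Moments.}
Let $U:=P-\sum_j\beta_j\tilde L_j$. This is the multilinear part of $V$, so $\|U\|_*\le\delta$. By Lemma~\ref{lem:newton},
\[
R=U(\X)+O\big(\eta(1+|S|)^{k-2}\big),\qquad |U_j(\bc)|\lesssim\eta^2,\qquad |\nabla U_k(\bc)|\lesssim\eta\|\bc\|_\infty .
\]
Hypercontractivity now gives \eqref{eq:R0}.

For \eqref{eq:R1} we may assume $q\ge2$. Let $\X'$ be an independent copy of $\X$ under the tilted law. The variables $X_i-X_i'$ are independent, symmetric, and bounded by $2$. Apply Jensen's inequality, condition on their absolute values, and use hypercontractivity. This gives
\begin{equation}\label{eq:symm}
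\|F(\X-\bmm)\|_{q,t}\le\|F(\X-\X')\|_{q,t}\le(2\sqrt q)^j\|F\|_*
\end{equation}
for every homogeneous multilinear $F$ of degree $j$. In particular $\|S\|_{r,t}\le t+2\sqrt r$ for $r\ge2$. So the term $O(\eta(1+|S|)^{k-2})$ contributes $O(\delta t^{k-2})$.

By Lemma~\ref{lem:yu} and $\eta\lesssim\delta$,
\begin{align*}
|U(t\bc)|&\lesssim t^k\eta^2\lesssim\delta t^{k-2}(1+\Delta),\\
|\nabla U(t\bc)|&\lesssim t^{k-1}\eta\|\bc\|_\infty+\delta t^{k-2}\lesssim\delta t^{k-2}\sqrt{1+\Delta}.
\end{align*}
Also $|\bmm|\le t$ and $|\bmm-t\bc|^2\le t(t-\bc\cdot\bmm)\le48\Delta$. The Hessian of $U$ is $O(\delta t^{k-2})$ on the ball of radius $t$. So the final bounds on $U$ and $\nabla U$ hold at $\bmm$ as well. Expand $U$ around $\bmm$ and apply \eqref{eq:symm} and \eqref{eq:deriv} to obtain
\[
\|U(\X)\|_{q,t}\lesssim\delta t^{k-2}\big(1+\Delta+\sqrt{q(1+\Delta)}\big)+\delta\sum_{j=2}^kq^{j/2}t^{k-j}.
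\]
This proves \eqref{eq:R1}, since $q\le20t^2$.

\medskip\noindent\emph{Step 2: Complex tilts.}
Let $\zeta:=t+i\xi$, and define $\E_\zeta$ by the same formula as $\E_t$. Then $\E_t[Re^{i\xi S}]=\E_t[e^{i\xi S}]\,\E_\zeta R$. On the strip $|\operatorname{Im}z|\le1$, the function $\tanh$ and each of its derivatives are bounded, $|\tanh z|\lesssim|z|$, and $|\tanh z-z|\lesssim|z|^3$. Put $\bmm_\zeta:=(\tanh(\zeta c_i))_i$ and $\bd:=\bmm_\zeta-\zeta\bc$. Then
\[
|\bmm_\zeta|\lesssim|\zeta|,\qquad |\bd|\lesssim|\zeta|^3\|\bc\|_\infty\eta .
\]

The function $\Lambda(\zeta):=\sum_i\ln\cosh(\zeta c_i)$ satisfies $\Lambda'=\bc\cdot\bmm_\zeta$. Moreover, $\Lambda''-1$ and $\Lambda^{(r)}$ for $3\le r\le k$ are all $O(|\zeta|^2\eta^2)$. Comparing coefficients of $u^j$ in
\[
\E_\zeta e^{uS-u^2/2}=\exp\big(\Lambda(\zeta+u)-\Lambda(\zeta)-u^2/2\big)
\]
gives $\E_\zeta h_j(S)=L_j(\bmm_\zeta)+O(|\zeta|^j\eta^2)$. By multilinearity, $\E_\zeta P(\X)=P(\bmm_\zeta)$. Hence
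\[
\E_\zeta R=V(\bmm_\zeta)+O(|\zeta|^k\eta^2).
\]
We have $V(\zeta\bc)=0$, and $|\nabla V(\zeta\bc)|\lesssim\delta|\zeta|^{k-2}$ because $\nabla V_k(\bc)=0$. So Taylor's formula and \eqref{eq:deriv} give $|V(\bmm_\zeta)|\lesssim\delta|\zeta|^{k-2}(|\bd|+|\bd|^2)$. Finally, $|\zeta|\le t(1+|\xi|)$, and Lemma~\ref{lem:yu} gives
\[
|\bd|+|\bd|^2\lesssim(1+|\xi|)^6(1+\Delta)^2t^2\eta .
\]
Together with $\eta\lesssim\delta$, these bounds prove \eqref{eq:R2}.
\end{IEEEproof}

Fix a Schwartz probability density $\kappa$ that is positive on $[-1,1]$ and whose Fourier transform is supported in $[-1,1]$.

\begin{lem}[Weighted anticoncentration]\label{lem:anti}
Suppose $\Delta\le t^2/96$, and let $F$ be a function on the cube of degree at most $4k$. Then
\begin{equation}\label{eq:decay}
|\E_t[Fe^{i\xi S}]|\lesssim\|F\|_{2,t}\,e^{-\xi^2/16},\qquad |\xi|\le1/\eta .
\end{equation}
If moreover $F\ge0$, then for all $y\in\R$ and $r\ge\eta$,
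\begin{equation}\label{eq:anti}
\E_t\big[F\,(1+|S-y|/r)^{-2}\big]\lesssim r\|F\|_{2,t}.
\end{equation}
\end{lem}
\begin{IEEEproof}
Let $v_i:=(1-m_i^2)\sin^2(\xi c_i)$ be the tilted variance of $e^{i\xi c_iX_i}$. By Lemma~\ref{lem:yu} and $\sin^2x\ge x^2-x^4/3$,
\[
\sum_iv_i\ge\xi^2/2-\xi^4\eta^2/3\ge\xi^2/6 .
\]
Expand $e^{i\xi S}$ in the orthonormal product basis of the tilted law. Its weight at level $j$ is the coefficient of $u^j$ in $\prod_i(1-v_i+uv_i)$. Taking $u=\frac14$ shows that the total weight up to level $4k$ is at most $4^{4k}e^{-\xi^2/8}$. Cauchy--Schwarz now gives \eqref{eq:decay}.

By Fourier inversion and \eqref{eq:decay}, $\E_t[F\kappa((S-y)/r)]\lesssim r\|F\|_{2,t}$ for $r\ge\eta$. So the same bound holds for $\E_t[F1\{|S-y|\le r\}]$. Summing over the radii $2^jr$ with weights $4^{-j}$ gives \eqref{eq:anti}.
\end{IEEEproof}

\subsection{Proof of the stop-loss comparison}

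\begin{IEEEproof}[Proof of Proposition~\ref{prop:stoploss}]
Let $t$ be the largest solution of $p(t)=\tau$. Recall that $|\beta_j|\le1$ and $\beta_k\ge\frac12$. So for large $\tau_0$ we have $t\asymp\tau^{1/k}$, $p'(t)\asymp t^{k-1}$, and $p''\ge0$ on $[t,\infty)$. Also, for some $b>0$ depending only on $k$, the difference $p(s)-\tau$ has the sign of $s-t$ and modulus at least $bt^{k-1}|s-t|$ for all $s\ge0$. We first prove the one-sided bound
\begin{equation}\label{eq:oneside}
\E\big[(P-\tau)_+1\{S\ge0\}\big]-\E\big[(p(Z)-\tau)1\{Z>t\}\big]\le C\delta^2t^{k-2}e^{-t^2/2}.
\end{equation}

Put $Y:=R/(bt^{k-2})$. On the event $S\ge0$,
\[
(P-\tau)_+\le(p(S)-\tau)1\{S>t\}+bt^{k-2}\Big(Y1\{S>t\}+(|Y|-t|S-t|)_+\Big).
\]
For the first term, use the identity
\[
(p(x)-\tau)1\{x>t\}=p'(t)(x-t)_++\int_t^\infty p''(s)(x-s)_+\,ds .
\]
Apply Lemma~\ref{lem:yu} at each $s\ge t$, and recall that $\E(Z-t)_+\asymp t^{-2}e^{-t^2/2}$. Treat the other two terms by \eqref{eq:tilt}. The left side of \eqref{eq:oneside} is then at most
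\begin{equation}\label{eq:bracket}
bt^{k-2}e^{-t^2/2}\Big[-\frac{b'\min\{\Delta,1\}}t+e^{-\Delta}(A_1+A_2)\Big],
\end{equation}
where $b'>0$ depends only on $k$, $g(s):=e^{-ts}1\{s>0\}$, and
\[
A_1:=\E_t[Yg(S-t)],\qquad A_2:=\E_t\big[(|Y|-t|S-t|)_+\,e^{-t(S-t)}1\{S\ge0\}\big].
\]
We must show that the bracket in \eqref{eq:bracket} is at most $C\delta^2$.

Let $\tilde Y:=\min\{|Y|,t^2\}$. Wherever the integrand of $A_2$ is nonzero, $e^{-t(S-t)}\le e^{\tilde Y}$. If $\delta_0$ is small, then $\|\tilde Y\|_{q,t}\le(q+\Delta)/20$ for all $q\ge1$. This follows from \eqref{eq:R1} when $q\le20t^2$, and it is trivial otherwise. Therefore
\begin{equation}\label{eq:expmom}
\E_te^{2\tilde Y}\le\sum_{q\ge0}\frac{(q+\Delta)^q}{10^qq!}\le\sum_{q\ge0}\frac{q^q+\Delta^q}{5^qq!}\le4e^{\Delta/5}.
\end{equation}
Set $\sigma:=C\delta(1+\Delta)$, with $C$ large enough that $\sigma\ge\max\{\|Y\|_{8,t},\eta\}$.

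\medskip\noindent\emph{Case 1: $\Delta\ge4\ln t$.}
By Cauchy--Schwarz and \eqref{eq:expmom}, $|A_1|+A_2\le2\E_t[|Y|e^{\tilde Y}]\lesssim\sigma e^{\Delta/10}$. Thus
\[
e^{-\Delta}(|A_1|+A_2)\lesssim e^{-\Delta/2}\le t^{-2},
\]
and the bracket is negative for large $t$.

\medskip\noindent\emph{Case 2: $\Delta<4\ln t$.}
Now Lemma~\ref{lem:anti} applies. We use it with $\Omega:=1+(Y/\sigma)^4$, which has degree at most $4k$ and satisfies $\|\Omega\|_{2,t}\le2$.

Consider $A_2$ first. Where $|Y|\le1$ and the integrand is nonzero, we have $e^{-t(S-t)}\le e$ and $|S-t|\le|Y|$. So there the integrand is $O(\sigma\Omega\,(1+|S-t|/\sigma)^{-2})$. By \eqref{eq:anti}, this part contributes $O(\sigma^2)$. The part where $|Y|>1$ contributes at most $\E_t[Y^2e^{\tilde Y}]\lesssim\sigma^2e^{\Delta/10}$. Hence
\begin{equation}\label{eq:A2}
e^{-\Delta}A_2\lesssim\delta^2 .
\end{equation}

For $A_1$, let $g_\eta$ be the convolution of $g$ with $\eta^{-1}\kappa(\cdot/\eta)$. The function $g$ has total variation $2$. Writing it as an integral of step functions gives
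\[
|g(s)-g_\eta(s)|\lesssim\int(1+|s-y|/\eta)^{-2}\,|dg|(y).
\]
Since $|Y|\le\sigma\Omega$, the bound \eqref{eq:anti} shows that replacing $g$ by $g_\eta$ changes $A_1$ by $O(\sigma\eta)$. Since $|\hat g|\le1/t$, Fourier inversion gives
\[
|A_1|\lesssim\sigma\eta+\frac1t\int_{|\xi|\le1/\eta}|\E_t[Ye^{i\xi S}]|\,d\xi .
\]
By \eqref{eq:decay}, the range $|\xi|>1/\|\bc\|_\infty$ contributes $O(\sigma\|\bc\|_\infty^2)=O(\sigma\eta)$. On the remaining range, use \eqref{eq:R2} together with \eqref{eq:decay} for $F=1$. This yields $|A_1|\lesssim(1+\Delta)^2t\delta\eta$. By Lemma~\ref{lem:yu}, $t^2\eta\lesssim\sqrt{\Delta(1+\Delta)}$, so
\[
e^{-\Delta}|A_1|\le\frac{C\delta\sqrt{\min\{\Delta,1\}}}t\le\frac{b'\min\{\Delta,1\}}t+O(\delta^2).
\]
With \eqref{eq:A2}, this bounds the bracket by $C\delta^2$ and proves \eqref{eq:oneside}.

\medskip
The right side of \eqref{eq:oneside} is $O(\delta^2\tau^{1-1/k}\overline\Phi(t))$, so it remains to treat $S\le0$. If $k$ is even, apply \eqref{eq:oneside} to $P(-\bz)$. This polynomial has the same $\bc$, $\beta_k$, and $\delta$, and $p(s)$ is replaced by $p(-s)$. Adding the two bounds proves the proposition.

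If $k$ is odd, then $p(S)\le\tau/2$ for $S\le0$. By \eqref{eq:R0} with $q=t^2$,
\[
\E\big[(P-\tau)_+1\{S\le0\}\big]\le\tau\,\E(2|R|/\tau)^{t^2}\le\tau(C\delta)^{t^2}\lesssim\delta^2\tau e^{-t^2},
\]
provided $C\delta_0\le1/e$. This is within the allowed error.
\end{IEEEproof}

\subsection{Application to level-$k$ Fourier weight}

To apply Proposition~\ref{prop:stoploss}, we need to know that $\beta_k$ is close to $1$. This follows from Eaton's comparison \cite{Eaton} and the classical isoperimetric argument for Gaussian chaos; see \cite{Ledoux}. Below, $t_0:=\overline\Phi^{-1}(a)$, and $o(1)$ tends to $0$ as $a\to0$ at a rate depending only on $k$.

\begin{lem}\label{lem:apriori}
If $f:\{\pm1\}^n\to[0,1]$ has mean $a$, then $\E[fP]\le\big((\beta_k)_++o(1)\big)\,a\,t_0^k/\sqrt{k!}$.
\end{lem}
\begin{IEEEproof}
Let $q:=t_0^2/k$, which is at least $4$ for small $a$. Every function $\psi(u)=(x+yu)_+^q$ has a convex second derivative. So $s\mapsto\psi(\sqrt s)+\psi(-\sqrt s)$ is convex, and Jensen's inequality gives $\E\psi(X_1)\le\E\psi(Z)$. Using H\"older's inequality and then replacing one coordinate at a time, we get
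\[
\E[fP]\le a^{1-1/q}\|P(\X)_+\|_q\le a^{1-1/q}\|P(\Z)_+\|_q .
\]
By Chebyshev's inequality, the set $A\subseteq\R^n$ on which $|\nabla^jP|\le C$ for all $0\le j<k$ has Gaussian measure at least $\frac12$. Let $r$ be the distance from $\Z$ to $A$. Taylor expansion at the nearest point of $A$ gives
\[
P(\Z)\le(\beta_k)_+r^k/\sqrt{k!}+C(1+r)^{k-1}.
\]
By Gaussian isoperimetry, $r$ is stochastically dominated by $|Z|$. To finish, note that $\|Z\|_{kq}^k\sim t_0^ke^{-k/2}$ and $a^{-1/q}\to e^{k/2}$, while the lower-order term has $L^q$ norm $O(t_0^{k-1})$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:small}]
Let $M:=\max_{B\in\mathcal B_w(a)}\W_w[B]$. The level-$k$ term alone gives
\begin{equation}\label{eq:Mlow}
\sqrt M\ge(1-o(1))\,a\,t_0^k/\sqrt{k!}.
\end{equation}
Suppose that $\W_w[f]\ge M$. Put $P:=\W_w[f]^{-1/2}\sum_jw_jf_j$, so that
\[
\|P\|_2\le\|P\|_w=1,\qquad \E[fP]=\W_w[f]^{1/2}\ge\sqrt M,
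\]
and use the notation \eqref{eq:defs}. By Lemma~\ref{lem:apriori} and \eqref{eq:Mlow}, $\beta_k\ge1-o(1)$. Hence $\delta^2\le1-\beta_k^2=o(1)$. Since $w_j\le1$ and $|\beta_j|\le\|P_j\|_2$,
\[
\|p\|_w^2=1-\sum_{j:\,w_j>0}\frac{\|P_j\|_2^2-\beta_j^2}{w_j}\le1-\delta^2 .
\]

Choose $\tau$ so that $B:=\{p>\tau\}$ has measure $a$. The coefficients of $p$ are bounded and $\beta_k\ge\frac12$. So for small $a$ we have $\tau\asymp t_0^k$, and $B$ is a half-line for odd $k$ and a union of two half-lines for even $k$. If all odd weights vanish, then $p$ is even and $B$ is symmetric. In every case $B\in\mathcal B_w(a)$. By \eqref{eq:dual}, Proposition~\ref{prop:stoploss}, and Cauchy--Schwarz,
\begin{align*}
\sqrt M\le a\tau+\E(P-\tau)_+&\le\int_Bp\,d\gamma+C\delta^2at_0^{k-1}\\
&\le\sqrt{1-\delta^2}\,\sqrt M+C\delta^2at_0^{k-1}.
\end{align*}
Lemma~\ref{lem:R} shows that $\delta>0$. Therefore $\sqrt M\le2Cat_0^{k-1}$, which contradicts \eqref{eq:Mlow} for small $a$. This proves the strict inequality. The assertion about the supremum follows from \eqref{eq:clt}.
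\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:chaos}]
The set $A:=\{P>\tau\}$ has density $a\le\tau^{-2}\le a_k$, and we may assume $a>0$. Take $w=(0,\dots,0,1)$, and let $B$ be the unique member of $\mathcal B_w(a)$. Decreasing $a_k$ if necessary, we have $h_k>0$ on $B$. Then
\[
\E(P-\tau)_+\le\W_k[A]^{1/2}-a\tau<\int_B(h_k-\tau)\,d\gamma\le\E(h_k(Z)-\tau)_+ .
\]
\end{IEEEproof}

\section{Open Problems}\label{sec:open}

Both of our main estimates leave a quantitative question.

\begin{problem}
At what rate can $\varepsilon_k$ in Theorem~\ref{thm:tail} tend to zero?
\end{problem}

By Theorem~\ref{thm:reduction}, the low-influence case of this question concerns only subsets of $\R$ with at most $k$ boundary points.

\begin{problem}
Does Theorem~\ref{thm:small} hold with $a_k=e^{-Ck}$ for a universal constant $C$?
\end{problem}

Up to the value of $C$, this would cover the whole range of the classical level-$k$ inequality.

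\end{document}
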